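\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{algorithm,algpseudocode}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\rd}{rd}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ev}{ev}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{Maintheorem}[theorem]{Main Theorem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
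\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Explicit number fields of bounded root discriminant]
{Number fields of bounded root discriminant with polylogarithmic
construction time and $O(N\log N)$ arithmetic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Golod and Shafarevich proved in 1964 that there are number fields of
arbitrarily large degree whose root discriminant stays bounded. These
fields yield dense lattices, good codes and tight worst-case to average-case
reductions, but the proof gives no efficient way to write them down. Peikert
and Rosen (STOC 2007) asked for an efficient construction. We give one. A
deterministic algorithm, on input $n$, describes in time $(\log n)^{O(1)}$ a
totally real field of degree $N\in[n,2n)$ whose root discriminant is bounded by
a constant, together with an integral basis. Any fixed finite set of primes can
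be made to split completely. No unproved hypothesis is used. Moreover, all
conjugates of an element, and the product of two elements, can be computed with
$O(N\log N)$ operations.

The main idea is to carry over to number fields the divide-and-conquer method
along Galois towers that Li, Liu, Ma, Wan and Xing used to encode algebraic
geometry codes. We build a tower
$K=K_t\supsetneq K_{t-1}\supsetneq\cdots\supsetneq K_0=F$ of unramified
quadratic extensions over a field $F$ of degree $O(\log N)$. Every computation
in $K$ then reduces to computations in $F$. The data defining the tower come
from subfields of degree $O(\log\log N)$, which are small enough for exhaustive
search.
\end{abstract}

\maketitle

\section{Introduction}
Number fields with small discriminant are a classical source of good lattices
and codes. They are the arithmetic counterparts of curves with many rational
points. In both settings, proving that good objects exist is one problem, and
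computing with them is another. For curves, polynomial-time constructions have
been known for decades. This paper gives such a construction for number fields.

Let $K$ be a totally real number field of degree $N$, with ring of integers
$\cO_K$, discriminant $\Delta_K$ and real embeddings
$\sigma_1,\dots,\sigma_N$. Its \emph{root discriminant} is
$\rd(K)=|\Delta_K|^{1/N}$. The evaluation map
\[
\ev_\infty:\cO_K\longrightarrow\R^N,\qquad
\alpha\longmapsto(\sigma_1(\alpha),\dots,\sigma_N(\alpha))
\]
sends $\cO_K$ to a lattice of covolume $\rd(K)^{N/2}$ whose nonzero vectors have
length at least $\sqrt N$. So if $\rd(K)=O(1)$, the lattice meets Minkowski's
bound on the shortest vector up to a constant factor. To use such a field in an
algorithm one has to carry out two steps.
\begin{itemize}
\item[(i)] Step 1: find the field $K$ and a $\Z$-basis of $\cO_K$.
\item[(ii)] Step 2: given coordinates in this basis, evaluate embeddings and
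multiply elements.
\end{itemize}
Exhaustive search solves Step 1 in time exponential in $N$. Even after a basis
has been found, the direct method for Step 2 takes on the order of $N^2$
operations.

\subsection{Related work}
The existence of infinitely many fields with bounded root discriminant follows
from the theorem of Golod and Shafarevich on class field towers \cite{GS64}. The
bound was lowered by Martinet \cite{Mar78} and by later authors, see
\cite{HMR21}. These fields have been used for sphere packings \cite{LT87},
error-correcting codes \cite{Len86,Gur03} and codes for fading channels
\cite{VL15}. The arguments show that a certain Galois group is infinite by
comparing its numbers of generators and relations. They do not produce
equations for the fields.

Peikert and Rosen \cite{PR07} used such fields to relate an average-case problem
to worst-case approximation of shortest vectors in ideal lattices, within a
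factor $O(\sqrt{\log N})$. They noted that no efficient construction of the
fields was known and posed the problem of finding one. They also observed that
root discriminant $O(N^{2/3-\varepsilon})$ would already improve on earlier
reductions. Cyclotomic fields, which are easy to construct and have fast
arithmetic, have root discriminant $N^{1+o(1)}$. We recall work of Bleher and
Chinburg on this problem that reaches root discriminant $O(N^\varepsilon)$ for
each fixed $\varepsilon>0$, although we have not been able to check its exact
statement. We know of no earlier polynomial-time construction with bounded root
discriminant. One obstacle is a theorem of Leshin \cite{Les13}: a fixed number
field has only finitely many solvable extensions of bounded derived length and
bounded root discriminant.

Our starting point is the work of Li, Liu, Ma, Wan and Xing \cite{LLMWX24} on
function fields. They take a tower of Galois extensions of constant degree,
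choose a basis adapted to the tower, and reduce multipoint evaluation in the top
field to multipoint evaluation in the bottom field. This encodes a large class
of algebraic geometry codes with $O(N\log N)$ operations. Also for function
fields, Couveignes and Gasnier \cite{CG24} obtained quasi-linear encoding from
large unramified abelian covers of a much smaller curve. Our top extension has
the same shape as theirs.

We use three further ideas from the literature. First, class groups of rank
linear in the degree can be produced by a ramified extension of a tower in which
many primes split. This is genus theory, see \cite{Haj97}. Second, a field of
small discriminant contains many small integers \cite{BST20,Cou20}. Third, units
of a field with a suitable non-cyclic Galois group can be obtained from its
subfields \cite{BBVLV17,BFHP22}.

\subsection{Our results and comparisons}
We prove two main results, one for each of the steps above. Throughout, $T$ is a
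fixed finite set of primes. We assume $2\in T$, which is no loss. All implied
constants may depend on $T$.

\begin{Maintheorem}\label{main:1}
There are a constant $C=C(T)$ and a deterministic algorithm with the following
property. Given a sufficiently large integer $n$, the algorithm runs in time
$(\log n)^{O(1)}$ and outputs a presentation of a totally real field $K$ of
degree $N$ such that
\[
n\le N<2n,\qquad \rd(K)\le C,\qquad
\text{every prime of $T$ splits completely in $K$.}
\]
The field comes with an integral basis, any element of which can be computed
from its index in time $(\log N)^{O(1)}$. In time $N^{O(1)}$ one can also find
$N$ linearly independent elements of $\cO_K$ all of whose conjugates have
absolute value at most $C^3$.
\end{Maintheorem}

The presentation consists of a field $F$ of degree $O(\log N)$ and elements
$a_1,\dots,a_t\in\cO_F$ with $K=F(\sqrt{a_1},\dots,\sqrt{a_t})$. Basis elements
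are output as products. Main Theorem~\ref{main:1} is proved in
Subsection~\ref{sec:mixed}.

\begin{remark}
Polynomial time in $N$ is what the problem of \cite{PR07} asks for. Within that
time we can also write out the full multiplication table of $\cO_K$, and we can
prescribe the degree to be any sufficiently large power of two
(Theorem~\ref{thm:kummer}). Every nonzero algebraic integer has a conjugate of
absolute value at least $1$, so the last assertion of Main
Theorem~\ref{main:1} is optimal up to the constant.
\end{remark}

\begin{Maintheorem}\label{main:2}
Let $K$ be a field from Main Theorem~\ref{main:1}, and represent elements by
their coordinates in its integral basis.
\begin{itemize}
\item[(i)] The map $\ev_\infty$ and its inverse can be computed with
$O(N\log N)$ arithmetic operations in $\R$.
\item[(ii)] For $p\in T$ and $k\ge1$, a ring isomorphism
$\cO_K/p^k\cO_K\to(\Z/p^k\Z)^N$ and its inverse can be computed with
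$O(N\log N)$ operations in $\Z/p^k\Z$.
\item[(iii)] Two elements of $\cO_K$ with $h$-bit coordinates can be multiplied
exactly with $O(N\log N)$ operations on integers of $O(h)+(\log N)^{O(1)}$ bits.
\end{itemize}
The algorithms use $O(N\log N)$ precomputed constants. Each of them can be found
to $k$ digits in time $(k\log N)^{O(1)}$.
\end{Maintheorem}

Main Theorem~\ref{main:2} follows from Theorem~\ref{thm:fft} and
Corollary~\ref{cor:mult}.

\begin{remark}
The operation count is that of the usual fast Fourier transform in the
cyclotomic field of degree $N=2^\kappa$. That field has root discriminant $N$,
and every prime that splits completely in it exceeds $N$. Our fields have
bounded root discriminant, and even the prime $2$ splits completely. On the
other hand, our constant $C$ is far larger than those of \cite{Mar78,HMR21}. We
have not tried to optimize it.
\end{remark}

\subsection{Our techniques}
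Suppose that $F$ has degree $d$ and bounded root discriminant, and that
$F(\sqrt{a_1}),\dots,F(\sqrt{a_t})$ are independent unramified quadratic
extensions. Put $K_j=F(\sqrt{a_1},\dots,\sqrt{a_j})$. We obtain a tower
\begin{equation}\label{eq:tower}
F=K_0\subsetneq K_1\subsetneq\cdots\subsetneq K_t=K
\end{equation}
of Galois extensions of degree $2$, with $N=2^td$ and $\rd(K)=\rd(F)$. The
embeddings of $K$ into $\R$ or $\Q_p$ play the role of the rational places in
\cite{LLMWX24}. We construct elements $y_j$ whose square-free products, with
coefficients in suitable fractional ideals of $F$, span exactly $\cO_K$. Writing
$\alpha=\alpha'+\alpha''y_t$ reduces an evaluation in $K_t$ to two evaluations
in $K_{t-1}$ and $O(N)$ further operations. After $t$ rounds we are left with
$2^t$ evaluations in $F$, so the total cost is
\[
O(Nt)+2^t\cdot O(d^2)=O(N(t+d)).
\]

The base field therefore needs no fast algorithm of its own if
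$d=O(\log N)$. This requires $t=\Omega(d)$ independent unramified extensions of
$F$. We get them from $S$-units, where $S$ is a fixed set of primes that split
completely in a class field tower. A field of degree $O(\log N)$ in such a tower,
and the required elements in it, can be found by a search of cost
$2^{O(\log N)}$. This already gives a polynomial-time construction. Leshin's
theorem does not apply, because the base field grows with $N$.

To reach polylogarithmic time we insert a second layer. We start from a field
$B$ of degree $O(\log\log N)$ and take a compositum $A$ of cyclic cubic
extensions of $B$, with $[A:\Q]=\Theta(\log N)$. We collect the $a_j$ from the
many cubic subextensions of $A/B$. Since $[A:B]$ is odd, taking norms shows that
elements collected from different subfields are independent modulo squares.
Hence we never need to search in a field of degree above $O(\log\log N)$.

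\subsection{Organization of the paper}
Section 2 collects facts on discriminants, class field towers and algorithms,
and describes the exhaustive search. Section 3 states four properties of a tower
\eqref{eq:tower} and derives from them an integral basis, fast arithmetic and
small integers. Section 4 constructs towers with these properties, first in
polynomial time and then in polylogarithmic time. Section 5 gives examples of
the resulting lattices and rings.

\section{Preliminary}
We refer to \cite{Neu99} for algebraic number theory and class field theory.

\subsection{Number fields}
For an algebraic number $\alpha$, let $\|\alpha\|$ be the largest absolute value
of a conjugate of $\alpha$. For an extension $M/L$ with relative discriminant
$\fd_{M/L}$ we have
$|\Delta_M|=|\Delta_L|^{[M:L]}\Nm(\fd_{M/L})$. Hence $\rd(L)\le\rd(M)$, with
equality when no finite prime ramifies. Suppose that $M/L$ is tamely ramified,
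and ramified only above a finite set $P$ of rational primes. Then the different
of $M/L$ divides $\prod_{p\in P}p$, so
\begin{equation}\label{eq:tame}
\rd(M)\le\rd(L)\prod_{p\in P}p .
\end{equation}

Let $L$ be totally real of degree $g$, and let all primes of a finite set $P$
split completely in $L$. By Dirichlet's theorem, the group of elements that are
units at all primes not above $P$ is
\begin{equation}\label{eq:units}
\cO_{L,P}^\times\cong\{\pm1\}\times\Z^{(|P|+1)g-1}.
\end{equation}
Its image in the $\F_2$-vector space $L^\times/L^{\times2}$ has dimension
$(|P|+1)g$.

\subsection{Class field towers}
We use the Golod--Shafarevich criterion in the following standard form
\cite{GS64,Mai96,TV02}. Let $\Sigma$ be a finite set of primes and $L$ a number
field. Consider the maximal unramified pro-$2$ extension of $L$ in which all
infinite places and all primes above $\Sigma$ split completely. If its Galois
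group needs at least $2+2\sqrt{u+1}$ generators, where $u$ is the dimension of
$\cO_{L,\Sigma}^\times$ modulo squares, then the group is infinite. The
following consequence is well known.

\begin{lemma}\label{lem:gs}
For every finite set $\Sigma$ of primes there are an integer $c_0$ and a chain
$\Q=B_0\subset B_1\subset\cdots$ of totally real fields such that
$[B_{i+1}:B_i]=2$, $\rd(B_i)\le c_0$, and all primes of $\Sigma$ split
completely in every $B_i$.
\end{lemma}
\begin{proof}
Take distinct primes $q_1,\dots,q_r\equiv1\pmod{8\prod_{p\in\Sigma}p}$ with
$r-1\ge2+2\sqrt{2|\Sigma|+3}$, and let $B_1=\Q(\sqrt{q_1\cdots q_r})$. The field
$\Q(\sqrt{q_1},\dots,\sqrt{q_r})$ is totally real and unramified over $B_1$,
with group $(\Z/2\Z)^{r-1}$, and the primes of $\Sigma$ split completely in it.
By \eqref{eq:units}, $u=2|\Sigma|+2$ for $B_1$. So the criterion gives an
infinite pro-$2$ group. Every open subgroup of it has an open subgroup of index
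$2$, and a descending chain of such subgroups defines the $B_i$. They satisfy
$\rd(B_i)=\rd(B_1)$ for $i\ge1$.
\end{proof}

\subsection{Algorithms in number fields}\label{sec:alg}
A number field is given by the multiplication table of a $\Q$-basis, which is an
integral basis unless we say otherwise. Ideals are given in Hermite normal form.
The following tasks take deterministic polynomial time, see
\cite{Len83,Len92,BL94}.
\begin{itemize}
\item[(a)] Arithmetic with elements and fractional ideals, linear algebra,
Chinese remaindering, and LLL reduction.
\item[(b)] Factoring polynomials over a number field, and in particular testing
whether an element is a square.
\item[(c)] Computing the ring of integers from an order and the list of primes
that divide the discriminant of that order.
\item[(d)] Decomposing a rational prime $p$ and computing valuations at the
primes above it, if $p$ is given in unary.
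\item[(e)] Determining signs at real embeddings, and computing to a given number
of digits the embeddings into $\R$, or into $\Q_p$ for a fixed completely split
prime $p$.
\end{itemize}
We also use the deterministic algorithm of Micciancio and Voulgaris \cite{MV13}.
It computes the Voronoi-relevant vectors of a lattice of rank $g$, of which
there are fewer than $2^{g+1}$, in time $2^{O(g)}$ times a polynomial in the
input size. The lattice may be given by an integral Gram matrix, since rational
vectors with that Gram matrix can be found in polynomial time. To find them,
diagonalize over $\Q$ and write each diagonal entry greedily as a sum of squares.

\subsection{Small integers and small extensions}
The next lemma and its proof are from \cite{BST20,Cou20}.

\begin{lemma}\label{lem:small}
Let $L$ be totally real of degree $g$ with $\rd(L)\le c$. Then $\cO_L$ contains
more than $g/2$ linearly independent elements with $\|\cdot\|\le c$, and $g$
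linearly independent elements with $\|\cdot\|\le c^2$.
\end{lemma}
\begin{proof}
Let $1\le\lambda_1\le\dots\le\lambda_g$ be the successive minima of $\cO_L$ for
$\|\cdot\|$. Minkowski's second theorem gives
$\lambda_1\cdots\lambda_g\le c^{g/2}$. For $i=\lfloor g/2\rfloor+1$ it follows
that $\lambda_i^{\lceil g/2\rceil}\le c^{g/2}$, so $\lambda_i\le c$. This is the
first claim. Let $W$ be the $\Q$-span of these $i$ elements. For a nonzero
linear form $f:L\to\Q$, the bilinear form $f(xy)$ is nondegenerate, so it cannot
vanish on $W\times W$. Hence the pairwise products of the $i$ elements span $L$.
\end{proof}

\begin{lemma}\label{lem:enum}
Fix $H\ge1$ with $H^2\in\Z$. Let $L$ be totally real of degree $g$, let
$a\in\cO_L$ be totally positive, and let $\fc$ be a fractional ideal with
$a\fc^2\subseteq\cO_L$. The set $\{\gamma\in\fc:\|a\gamma^2\|\le H^2\}$ has at
most $(2H+1)^g$ elements. It can be listed in time $2^{O(g)}$ times a polynomial
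in the input size. In particular, this applies to
$\{\gamma\in\cO_L:\|\gamma\|\le H\}$.
\end{lemma}
\begin{proof}
The form $\Tr(a\gamma\gamma')$ on $\fc$ is integral and positive definite. For
$\gamma\ne0$ the integer $a\gamma^2$ is totally positive, so
$\Tr(a\gamma^2)\ge g$ by the inequality of arithmetic and geometric means. Our
set lies in the ball of radius $H\sqrt g$ for this form. By comparing volumes,
the ball contains at most $(2H+1)^g$ lattice points. A nonzero lattice point is
outside the Voronoi cell of the origin, so it can be shortened by subtracting a
Voronoi-relevant vector. Therefore a breadth-first search from the origin, which
adds relevant vectors and stays in the ball, finds all lattice points of the
ball. We keep those for which $H^2-a\gamma^2$ has no negative conjugate.
\end{proof}

\begin{lemma}\label{lem:ext}
Fix an integer $c$, and let $L$ be totally real of degree $g$. Every totally real
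extension $M/L$ of degree $2$ or $3$ with $\rd(M)\le c$ is generated by an
algebraic integer $\theta$ with $\|\theta\|\le c$. In time $2^{O(g)}$ times a
polynomial in the input size, one can produce a list of $2^{O(g)}$ fields that
consists of all such $M$, possibly with repetitions. Each entry comes with an
integral generator satisfying $\|\theta\|=O(1)$ and an integral basis whose
multiplication table has size $g^{O(1)}$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:small}, $\cO_M$ has more than $[M:\Q]/2\ge g$ independent
elements with $\|\cdot\|\le c$. One of them, $\theta$, is not in $L$. It
generates $M/L$ because the degree is prime. The coefficients of its minimal
polynomial over $L$ lie in $\cO_L$ and satisfy $\|\cdot\|\le3c^3$.

We may assume $\rd(L)\le c$, as otherwise the list is empty. By
Lemma~\ref{lem:enum} we can list the $2^{O(g)}$ monic polynomials of degree $2$
or $3$ with such coefficients. For each irreducible one, with root $\theta$, the
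order $\cO_L[\theta]$ has discriminant of absolute value $2^{O(g)}$. We factor
this number by trial division and compute the ring of integers. We keep the
field if it is totally real with root discriminant at most $c$. Finally we
LLL-reduce its integral basis for the trace form. By Lemma~\ref{lem:small}, the
reduced basis elements satisfy $\|\cdot\|\le2^{O(g)}$. By Cramer's rule, the
entries of the multiplication table then have $g^{O(1)}$ bits.
\end{proof}

\section{Arithmetic in a Galois tower of number fields}\label{sec:tower}
In this section we reduce computations in
$K=F(\sqrt{a_1},\dots,\sqrt{a_t})$ to computations in $F$. We assume the
following about the data $(F;a_1,\dots,a_t)$.

\bigskip
\begin{center}
\fbox{\begin{minipage}{0.9\textwidth}
\begin{center}{\bf Properties of the data $(F;a_1,\dots,a_t)$ \ (P)}\end{center}
\begin{itemize}
\item[(i)] $F$ is totally real of degree $d$, and every prime of $T$ splits
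completely in $F$.
\item[(ii)] The $a_j\in\cO_F$ are nonzero and linearly independent in
$F^\times/F^{\times2}$.
\item[(iii)] For each $j$ there is an ideal $\fa_j$ with $a_j\cO_F=\fa_j^2$.
\item[(iv)] Each $a_j$ is totally positive, and is a square in $F_\fp$ for every
prime $\fp$ above $T$.
\end{itemize}
\end{minipage}}
\end{center}
\bigskip

A \emph{presentation} of $K$ consists of the multiplication table of $\cO_F$,
the elements $a_j$ and the ideals $\fa_j$. We write $\Lambda$ for its length in
bits. By (ii) and Kummer theory, \eqref{eq:tower} is a tower of quadratic
extensions, $\Gal(K/F)\cong(\Z/2\Z)^t$, and $N=[K:\Q]=2^td$. By (i) and (iv),
$K$ is totally real and every prime of $T$ splits completely in $K$.

Using the Chinese remainder theorem, choose $b_j\in\fa_j$ such that
$b_j\fa_j^{-1}$ is coprime to $2$. For $I\subseteq\{1,\dots,t\}$ define
\[
y_j=\frac{b_j+\sqrt{a_j}}2,\qquad y_I=\prod_{j\in I}y_j,\qquad
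\fc_I=\prod_{j\in I}\fa_j^{-1}.
\]
The following lemma is the counterpart of the tower-adapted basis of a
Riemann--Roch space in \cite{LLMWX24}.

\begin{lemma}\label{lem:basis}
If {\rm(P)} holds, then $\cO_K=\bigoplus_I\fc_Iy_I$ and $\rd(K)=\rd(F)$.
\end{lemma}
\begin{proof}
We first show that $b_j^2-a_j\in4\fa_j^2$. At a prime not above $2$ this is
clear, since $b_j^2$ and $a_j$ lie in $\fa_j^2$. At $\fp\mid2$ we have
$F_\fp=\Q_2$ and $a_j=r^2$ with $r\in\Q_2$. The elements $b_j$ and $r$ both have
the valuation of $\fa_j$. So $b_j/r$ is a unit of $\Z_2$, and
$b_j^2-a_j=r^2\big((b_j/r)^2-1\big)\in8r^2\Z_2$.

For $\gamma\in\fa_j^{-1}$, the element $\gamma y_j$ has relative trace
$\gamma b_j\in\cO_F$ and relative norm $\gamma^2(b_j^2-a_j)/4\in\cO_F$. It is
therefore integral. Taking products shows that $\cO=\bigoplus_I\fc_Iy_I$ is
contained in $\cO_K$.

Let $\bar y_j$ be the conjugate of $y_j$ over $F$. The matrix
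$(\sigma(y_I))_{\sigma\in\Gal(K/F),\,I}$ is the Kronecker product of the
matrices $\left(\begin{smallmatrix}1&y_j\\1&\bar y_j\end{smallmatrix}\right)$.
Since $(y_j-\bar y_j)^2=a_j$, the square of its determinant is
$\prod_ja_j^{2^{t-1}}$. Hence the discriminant of the $\cO_F$-module $\cO$ is
\[
\prod_ja_j^{2^{t-1}}\cdot\prod_I\fc_I^2
=\prod_j\big(a_j\fa_j^{-2}\big)^{2^{t-1}}=\cO_F .
\]
This discriminant is also the product of $\fd_{K/F}$ and the square of the index
ideal of $\cO$ in $\cO_K$. Both are integral ideals, so both are trivial.
\end{proof}

Let $\gamma_{I,1},\dots,\gamma_{I,d}$ be the Hermite normal form basis of
$\fc_I$. By Lemma~\ref{lem:basis}, the elements
\begin{equation}\label{eq:basis}
\omega_{I,i}=\gamma_{I,i}\,y_I\qquad(I\subseteq\{1,\dots,t\},\ 1\le i\le d)
\end{equation}
form an integral basis of $K$. Given $(I,i)$, this product can be written down
in time $\Lambda^{O(1)}$.

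We now describe the evaluation algorithm. Let $v\in T\cup\{\infty\}$, and put
$\Z_\infty=\Q_\infty=\R$. There are $d$ embeddings $\tau:F\to\Q_v$. For each of
them, let $\eta_{j,\tau}^0$ and $\eta_{j,\tau}^1$ be the two numbers
$\big(\tau(b_j)\pm\sqrt{\tau(a_j)}\big)/2\in\Q_v$. The $N$ embeddings of $K$ into
$\Q_v$ are the maps $\sigma_{\tau,J}$, for $J\subseteq\{1,\dots,t\}$, where
$\sigma_{\tau,J}$ extends $\tau$ and sends $y_j$ to $\eta_{j,\tau}^1$ if
$j\in J$ and to $\eta_{j,\tau}^0$ otherwise. We write
$\ev_v(\alpha)=(\sigma_{\tau,J}(\alpha))_{\tau,J}$.

If $v=p$, let $\pi_{j,\tau}$ be the power of $p$ that generates the ideal
$\tau(\fa_j)\Z_p$. If $v=\infty$, let $\pi_{j,\tau}=1$. The constants used by the
algorithm are
\[
z_{j,\tau}^\epsilon=\eta_{j,\tau}^\epsilon/\pi_{j,\tau}\quad(\epsilon=0,1),
\qquad
W_I=\Big(\tau(\gamma_{I,i})\prod_{j\in I}\pi_{j,\tau}\Big)_{\tau,\,i}.
\]

\begin{algorithm}[ht]
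\caption{Evaluation of all embeddings}\label{alg:ev}
\begin{algorithmic}[1]
\Require The coordinates $x_I=(x_{I,i})_i$ of
$\alpha=\sum_{I,i}x_{I,i}\,\omega_{I,i}$.
\Ensure $\ev_v(\alpha)$.
\State For each $I$, compute the vector $(w_\tau(I))_\tau=W_Ix_I$.
\For{$j=1$ to $t$}
\For{each $\tau$ and each $I$ with $j\notin I$}
\State $(w',w'')\gets\big(w_\tau(I),\,w_\tau(I\cup\{j\})\big)$
\State $w_\tau(I)\gets w'+z_{j,\tau}^0w''$ \ and \
$w_\tau(I\cup\{j\})\gets w'+z_{j,\tau}^1w''$
\EndFor
\EndFor
\State \Return $(w_\tau(J))_{\tau,J}$
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:fft}
Assume {\rm(P)} and let $v\in T\cup\{\infty\}$. Algorithm~\ref{alg:ev} computes
the map $\ev_v$ with $O(N(d+t))$ operations in $\Z_v$. This map is a ring
isomorphism $\cO_K\otimes\Z_v\to\Z_v^N$, and its inverse can be computed with
$O(N(d+t))$ operations as well. The two algorithms use $O(Nd+td)$ constants from
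$\Z_v$, each computable to $k$ digits in time $(k\Lambda)^{O(1)}$.
\end{theorem}
\begin{proof}
Write $\alpha=\sum_I\alpha_Iy_I$. After line 1 we have
$w_\tau(I)=\tau(\alpha_I)\prod_{j\in I}\pi_{j,\tau}$. Consider the multilinear
polynomial $f_\tau=\sum_Iw_\tau(I)\prod_{j\in I}Z_j$. Then
$\sigma_{\tau,J}(\alpha)$ is the value of $f_\tau$ at the point with
$Z_j=z_{j,\tau}^1$ for $j\in J$ and $Z_j=z_{j,\tau}^0$ for $j\notin J$. Round $j$
of the loop substitutes the two possible values of $Z_j$, which amounts to
passing from $K_{j-1}$ to $K_j$. So the output is correct. Line 1 costs at most
$2^t\cdot2d^2=2Nd$ operations, and each of the $t$ rounds costs $2N$.

It remains to see that each stage is defined and invertible over $\Z_v$. For
$v=\infty$ this is clear, so let $v=p$. Since $\fa_j^{-1}y_j$ consists of
integers, $z_{j,\tau}^\epsilon\in\Z_p$. The linear map in line 5 has determinant
$z_{j,\tau}^1-z_{j,\tau}^0=\pm\sqrt{\tau(a_j)}/\pi_{j,\tau}$, and this is a unit
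by (iii). Since $p$ splits completely in $F$, the embeddings $\tau$ identify
$\fc_I\otimes\Z_p$ with
$\prod_\tau\big(\prod_{j\in I}\pi_{j,\tau}^{-1}\big)\Z_p$. Hence
$W_I\in\GL_d(\Z_p)$.

Thus $\ev_v$ is bijective, and it is a ring homomorphism by definition. We
invert it by undoing the stages in reverse order. The constants are the entries
of the matrices $W_I$, of the $2\times2$ matrices in line 5, and of their
inverses. They are computed by the algorithms of Subsection~\ref{sec:alg}.
\end{proof}

\begin{corollary}\label{cor:mult}
Assume {\rm(P)}. For $p\in T$, multiplication in $\cO_K/p^k\cO_K$ takes
$O(N(d+t))$ operations in $\Z/p^k\Z$. Two elements of $\cO_K$ with $h$-bit
coordinates can be multiplied exactly with $O(N(d+t))$ operations modulo $2^k$,
where $k=2h+\Lambda^{O(1)}$.
\end{corollary}
\begin{proof}
For the first claim, reduce Theorem~\ref{thm:fft} modulo $p^k$. Then evaluate
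both factors, multiply coordinatewise and invert.

For the second claim we bound the product, using $v=\infty$. All entries of the
matrices $W_I$ and of the $2\times2$ matrices are at most $2^{\Lambda^{O(1)}}$ in
absolute value. Their determinants have absolute values
$\Nm(\fc_I)|\Delta_F|^{1/2}$ and $\sqrt{\tau(a_j)}\ge\|a_j\|^{-(d-1)/2}$, which
are at least $2^{-\Lambda^{O(1)}}$. By Cramer's rule, each of the $t+1$ stages
and its inverse increases the largest coordinate by a factor of at most
$2^{\Lambda^{O(1)}}$. So the coordinates of the product have at most
$2h+\Lambda^{O(1)}$ bits. They are determined by their residues modulo $2^k$ for
$k$ of this size, and $2\in T$.
\end{proof}

The search for small integers also descends to the base field.

\begin{proposition}\label{prop:short}
Assume {\rm(P)} and $\rd(F)\le C$ for a fixed integer $C$. In time
$2^{t+O(d)}\Lambda^{O(1)}$ one can find $N$ linearly independent elements of
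$\cO_K$ with $\|\cdot\|\le C^3$.
\end{proposition}
\begin{proof}
By Lemmas~\ref{lem:small} and~\ref{lem:enum}, we can find linearly independent
$\mu_1,\dots,\mu_d\in\cO_F$ with $\|\mu_i\|\le C^2$. For each $I$ put
$a_I=\prod_{j\in I}a_j$, so that $a_I\fc_I^2=\cO_F$. The lattice
\[
\big\{\big(\sqrt{\tau(a_I)}\,\tau(\gamma)\big)_\tau:\gamma\in\fc_I\big\}
\subset\R^d
\]
has covolume $\Nm(a_I)^{1/2}\Nm(\fc_I)|\Delta_F|^{1/2}=|\Delta_F|^{1/2}\le C^{d/2}$.
By Minkowski's first theorem there is a nonzero $\delta_I\in\fc_I$ with
$\|a_I\delta_I^2\|\le C$, and Lemma~\ref{lem:enum} finds one. The element
$\delta_I\sqrt{a_I}$ is integral because its square is. The $\sqrt{a_I}$ form a
basis of $K$ over $F$. Hence the $N$ integers $\mu_i\delta_I\sqrt{a_I}$ are
linearly independent over $\Q$, and they satisfy $\|\cdot\|\le C^{5/2}$.
\end{proof}

\section{Instantiations}
We now construct data satisfying (P), with $d=O(\log N)$ and bounded root
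discriminant. Fix the following objects, which depend only on $T$.
\begin{itemize}
\item A set $S$ of $5|T|+1$ primes congruent to $1$ modulo $8\prod_{p\in T}p$,
and their product $m$. All primes of $T$ split in $\Q(\sqrt m)$, and only the
primes of $S$ ramify in it.
\item A set $R$ of $|S|+|T|+2$ primes congruent to $1$ modulo $3$, disjoint from
$S\cup T$.
\item The integer $c_0$ of Lemma~\ref{lem:gs} for $\Sigma=R\cup S\cup T$, and
$C=c_0\,m\prod_{p\in R}p$.
\end{itemize}

\subsection{The bottom field}

\begin{proposition}\label{prop:base}
Given a power of two $e$, one can find in time $2^{O(e)}$ a totally real field
$B$ of degree $e$ with $\rd(B)\le c_0$ in which all primes of $\Sigma$ split
completely. Its multiplication table has size $e^{O(1)}$.
\end{proposition}
\begin{proof}
Start with the list consisting of $\Q$. Given a list of fields of degree $2^i$,
apply Lemma~\ref{lem:ext} with $c=c_0$ to each of them. Keep the quadratic
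extensions in which the primes of $\Sigma$ split completely. By induction, the
list in degree $2^i$ contains a field isomorphic to the field $B_i$ of
Lemma~\ref{lem:gs}, so it is never empty. The list in degree $e$ has length at
most $\prod_{2^i<e}2^{O(2^i)}=2^{O(e)}$, and the running time obeys the same
bound.
\end{proof}

\subsection{Kummer extensions}
Call a field $L$ \emph{admissible} if it is totally real, $\rd(L)\le C/m$, and
all primes of $S\cup T$ split completely in $L$. For such a field, let
$V(L)\subseteq L^\times/L^{\times2}$ be the subspace of classes of elements that
\begin{itemize}
\item[(a)] are totally positive,
\item[(b)] are squares in $L_\fp$ for all primes $\fp$ above $T$, and
\item[(c)] have even valuation at all primes not above $S$.
\end{itemize}

\begin{lemma}\label{lem:kummer}
Let $L$ be an admissible field of degree $g$.
\begin{itemize}
\item[(i)] The classes in $V(L)$ that are represented by elements of
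$\cO_{L,S}^\times$ form a subspace of dimension at least $(|S|-3|T|)g$.
\item[(ii)] Every class in $V(L)$ has a representative $a\in\cO_L$ with
$\|a\|\le4C^2$. Such representatives for all classes can be listed in time
$2^{O(g)}$ times a polynomial in the input size.
\item[(iii)] Suppose that $a_1,\dots,a_t\in\cO_L$ represent classes in $V(L)$,
and that $m,a_1,\dots,a_t$ are linearly independent in $L^\times/L^{\times2}$.
Let $F=L(\sqrt m)$. Then $(F;a_1,\dots,a_t)$ satisfies {\rm(P)}, and
$\rd(F)\le C$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) By \eqref{eq:units}, the classes of elements of $\cO_{L,S}^\times$ form a
space of dimension $(|S|+1)g$, and they all satisfy (c). Condition (a) consists
of $g$ linear equations. There are $|T|g$ primes above $T$, each with completion
some $\Q_p$, and $\Q_p^\times/\Q_p^{\times2}$ has dimension at most $3$. So (b)
consists of at most $3|T|g$ linear equations.

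(ii) Let $a$ represent a nontrivial class in $V(L)$. The field $M=L(\sqrt a)$ is
totally real by (a). It is unramified above $2$ by (b), and at the odd primes
not above $S$ by (c). The primes of $S$ are odd, so $M/L$ is tame, and
\eqref{eq:tame} gives $\rd(M)\le C$. By Lemma~\ref{lem:ext}, $M=L(\theta)$ with
$\theta$ integral and $\|\theta\|\le C$. If $\bar\theta$ is its conjugate over
$L$, then $(\theta-\bar\theta)^2\in\cO_L$ represents the class of $a$, and
$\|(\theta-\bar\theta)^2\|\le4C^2$.

To list $V(L)$, enumerate the nonzero integers with $\|\cdot\|\le4C^2$ by
Lemma~\ref{lem:enum}. Their norms are $2^{O(g)}$, so we can factor the ideals
they generate and test (a)--(c). Repeated classes are removed by testing products
for being squares.

(iii) The field $F$ is the compositum of $L$ and $\Q(\sqrt m)$. It is totally
real, the primes of $T$ split completely in it, and $\rd(F)\le C$ by
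\eqref{eq:tame}. The kernel of $L^\times/L^{\times2}\to F^\times/F^{\times2}$ is
generated by $m$, so the $a_j$ remain independent in $F$. Every prime of $L$
above $S$ ramifies in $F$, because $m$ has valuation $1$ there. Together with
(c), this shows that $a_j$ has even valuation at every prime of $F$. Finally,
(a) and (b) persist in $F$.
\end{proof}

In the situation of (iii) we have $\cO_F=\cO_L[(1+\sqrt m)/2]$, since $m$ is
coprime to $\Delta_L$. We can now prove the polynomial-time version of the
construction.

\begin{theorem}\label{thm:kummer}
Given a sufficiently large power of two $N$, one can compute in time $N^{O(1)}$ a
presentation satisfying {\rm(P)} of a field $K$ of degree $N$, with
$\rd(K)\le C$, $d=O(\log N)$ and $\Lambda=(\log N)^{O(1)}$.
\end{theorem}
\begin{proof}
Let $N=2^\kappa$, and let $e$ be the least power of two with $e\ge\kappa$. Find
the field $B$ of Proposition~\ref{prop:base}. It is admissible. Put
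$t=\kappa-\log_2(2e)$, so that $1\le t\le e$ for large $N$. By
Lemma~\ref{lem:kummer}(i), $\dim V(B)\ge(2|T|+1)e\ge t+1$. List $V(B)$, and
choose $a_1,\dots,a_t$ greedily so that $m,a_1,\dots,a_t$ are independent. To
test independence, try all subset products. Then apply
Lemma~\ref{lem:kummer}(iii) with $F=B(\sqrt m)$, which has degree
$d=2e<4\kappa$. The ideals $\fa_j$ are found by factoring $a_j\cO_F$, whose norm
is $2^{O(e)}$.

All this takes time $2^{O(e)}=N^{O(1)}$, and the output has $e^{O(1)}$ bits. The
degree of $K$ is $2^td=N$, and $\rd(K)=\rd(F)\le C$ by Lemma~\ref{lem:basis}.
\end{proof}

\subsection{Mixed extensions}\label{sec:mixed}
We next insert a layer of cubic extensions, which allows $B$ to be exponentially
smaller. Let $B$ be a field of degree $e$ from Proposition~\ref{prop:base}. Call
a cyclic cubic extension of $B$ \emph{good} if it is unramified outside the
primes above $R$, and all primes above $S\cup T$ split completely in it.

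A compositum of good extensions is totally real, because it is Galois of odd
degree over $B$. It is tame over $B$, because $3\notin R$. By \eqref{eq:tame} it
is admissible, and each of its cubic subextensions over $B$ is good.

\begin{lemma}\label{lem:cubic}
For $1\le s\le e$ there is a compositum $A$ of good extensions with
$\Gal(A/B)\cong(\Z/3\Z)^s$. One can compute $\cO_A$, and the rings of integers of
all $(3^s-1)/2$ cubic subextensions of $A/B$, in time $2^{O(e)}$.
\end{lemma}
\begin{proof}
Let $P=S\cup T$ and $\fm=\big(\prod_{p\in R}p\big)\cO_B$. Let $G$ be the quotient
of the ray class group of $B$ modulo $\fm$ by the classes of the primes above
$P$. There is an exact sequence
\[
\cO_{B,P}^\times\longrightarrow(\cO_B/\fm)^\times\longrightarrow G .
\]
The primes of $R$ split completely in $B$ and are congruent to $1$ modulo $3$, so
the middle group has $3$-rank $|R|e$. By \eqref{eq:units}, the finite abelian
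group $G$ has a subgroup of $3$-rank at least $|R|e-(|P|+1)e=e$. Hence $G$ itself
has $3$-rank at least $e$. By class field theory, $G/G^3$ is the Galois group of
an extension of $B$ that is unramified outside $R$ and in which the primes above
$P$ split completely. So the compositum of all good extensions has degree at
least $3^e$ over $B$.

Good extensions have root discriminant at most $C$, so Lemma~\ref{lem:ext} lists
all of them. We recognize them by testing whether the discriminant of the cubic
polynomial is a square, computing the field discriminant, and decomposing the
primes of $P$. Choose $B(\theta_1),\dots,B(\theta_s)$ from the list greedily, so
that the minimal polynomial of each $\theta_i$ is irreducible over
$B(\theta_1,\dots,\theta_{i-1})$. This is possible because $s\le e$. Put
$A=B(\theta_1,\dots,\theta_s)$.

Throughout we use the basis formed by the products of a basis of $\cO_B$ with
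the monomials $\theta_1^{i_1}\cdots\theta_s^{i_s}$, where $0\le i_j\le2$. Its
multiplication table has size $2^{O(e)}$. Every prime dividing the discriminant
of the order $\cO_B[\theta_1,\dots,\theta_s]$ divides the discriminant of some
$\cO_B[\theta_i]$, and those discriminants are $2^{O(e)}$. So we can find these
primes by trial division and compute $\cO_A$. The group $\Gal(A/B)$ is obtained
by factoring the $s$ cubic polynomials. For each subgroup of index $3$, linear
algebra gives the fixed field $L$ and the ring $\cO_L=\cO_A\cap L$.
\end{proof}

For a cubic subextension $L$ of $A/B$, put
\[
V^0(L)=\{a\in V(L):\ \Nm_{L/B}(a)\text{ is a square in }B\}.
\]

\begin{lemma}\label{lem:indep}
Each space $V^0(L)$ has dimension at least $e$. The natural map
\[
\langle m\rangle\oplus\bigoplus_LV^0(L)\longrightarrow A^\times/A^{\times2}
\]
is injective, where $\langle m\rangle$ is a group of order two and $L$ runs over
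the cubic subextensions of $A/B$. The image of each $V^0(L)$ lies in $V(A)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:kummer}(i), the classes of $S$-units in $V(L)$ form a space of
dimension at least $3e(|S|-3|T|)$. The norm maps this space to the classes of
$S$-units of $B$, which form a space of dimension $(|S|+1)e$. The kernel is
contained in $V^0(L)$ and has dimension at least
\[
(2|S|-9|T|-1)e=(|T|+1)e\ge e .
\]

Suppose that $m^\epsilon\prod_La_L$ is a square in $A$, where
$\epsilon\in\{0,1\}$ and $a_L\in L^\times$ represents a class in $V^0(L)$. Take
the norm to $B$. Each $\Nm_{A/B}(a_L)$ is a square and $[A:B]$ is odd, so
$m^\epsilon$ is a square in $B$. Since $m$ has valuation $1$ at the primes above
$S$, we get $\epsilon=0$.

Now fix one subextension $L_0$ and take the norm to $L_0$. For $L\ne L_0$, the
element
\[
\Nm_{A/L_0}(a_L)=\Nm_{L/B}(a_L)^{[A:LL_0]}
\]
is a square. The remaining factor is $\Nm_{A/L_0}(a_{L_0})=a_{L_0}^{[A:L_0]}$,
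an odd power of $a_{L_0}$. So $a_{L_0}$ is a square in $L_0$. As $L_0$ was
arbitrary, the map is injective. The last claim holds because conditions
(a)--(c) are preserved by passing from $L$ to $A$.
\end{proof}

\begin{theorem}\label{thm:mixed}
Given a sufficiently large integer $n$, one can compute in time
$(\log n)^{O(1)}$ a presentation satisfying {\rm(P)} of a field $K$ of degree
$N\in[n,2n)$, with $\rd(K)\le C$ and $d=O(\log n)$.
\end{theorem}
\begin{proof}
Let $\kappa=\lceil\log_2n\rceil$. Let $e$ be the least power of two with
$e\ge\log_2\kappa$, and let $s$ be the least positive integer with
$e3^s\ge3\kappa$. For large $n$ we have $3\le e<3\kappa$. Then
$e3^e\ge3\kappa$, so $s\le e$, and by minimality $e3^s<9\kappa$. Note that
$2^{O(e)}=\kappa^{O(1)}$.

Compute $B$ by Proposition~\ref{prop:base}, and compute $A$ and its cubic
subextensions by Lemma~\ref{lem:cubic}. Each cubic subextension $L$ has degree
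$3e$ over $\Q$. By Lemma~\ref{lem:kummer}(ii) we can list $V(L)$ in time
$2^{O(e)}$. We then select $V^0(L)$ by testing norms, and choose $e$ independent
elements of it greedily, trying all subset products. In total we obtain
\[
e\cdot\frac{3^s-1}2\ \ge\ \frac{e3^s}3\ \ge\ \kappa
\]
elements of $\cO_A$. By Lemma~\ref{lem:indep} they represent classes in $V(A)$,
and together with $m$ they are linearly independent modulo squares.

Let $F=A(\sqrt m)$, which has degree $d=2e3^s<18\kappa$. Let $t$ be the least
integer with $2^td\ge n$. For large $n$ we have $1\le t\le\kappa$, and
$N=2^td<2n$. Let $a_1,\dots,a_t$ be any $t$ of the elements found above. By
Lemma~\ref{lem:kummer}(iii) with $L=A$, the data $(F;a_1,\dots,a_t)$ satisfy (P)
and $\rd(F)\le C$. Lemma~\ref{lem:basis} then gives $\rd(K)\le C$.

It remains to compute the ideals $\fa_j$. Each $a_j$ lies in a field of degree
$3e$ and satisfies $\|a_j\|\le4C^2$. Its norm from that field is at most
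$(4C^2)^{3e}=\kappa^{O(1)}$. So we can find the rational primes dividing this
norm, decompose them in $F$, and factor $a_j\cO_F$, all in time $\kappa^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Main Theorems~\ref{main:1} and~\ref{main:2}]
Take the presentation from Theorem~\ref{thm:mixed}. It satisfies
$d+t=O(\log N)$ and $\Lambda=(\log N)^{O(1)}$. By (P), the field $K$ is totally
real and the primes of $T$ split completely in it. The integral basis is
\eqref{eq:basis}. The small integers come from Proposition~\ref{prop:short},
whose running time is now $N^{O(1)}$. This proves Main Theorem~\ref{main:1}. Main
Theorem~\ref{main:2} is Theorem~\ref{thm:fft} together with
Corollary~\ref{cor:mult}.
\end{proof}

\section{Examples for lattices and rings}
In this section $K$ is a field from Main Theorem~\ref{main:1}.

\begin{example}[Lattices with large product distance]
The lattice $\ev_\infty(\cO_K)\subset\R^N$ has covolume at most $C^{N/2}$. Every
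nonzero vector $x$ in it satisfies $|x_1x_2\cdots x_N|\ge1$, since this product
is the norm of a nonzero algebraic integer. It follows that $x$ has length at
least $\sqrt N$, so the packing density is $2^{-O(N)}$. Lattices with these
properties are the ones used for fading channels in \cite{VL15}. The entries of
our generator matrix are
$\tau(\gamma_{I,i})\prod_{j\in I}\eta_{j,\tau}^{\epsilon_j}$ with
$\epsilon_j\in\{0,1\}$. Any one of them can be computed to $k$ digits in time
$(k\log N)^{O(1)}$. The matrix and its inverse can be applied to a vector with
$O(N\log N)$ operations.
\end{example}

\begin{example}[Fields for worst-case to average-case reductions]
The reduction of \cite{PR07} allows preprocessing that depends on the number
field. Our results produce, in polynomial time, the field, its multiplication
table and $N$ independent integers $\beta_1,\dots,\beta_N$ with
$\|\beta_i\|\le C^3$. From these one also gets a short integral basis. Choose a
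basis of $\cO_K$ that is triangular with respect to the $\beta_i$. Its diagonal
coefficients have absolute value at most $1$, and the other coefficients can be
reduced modulo $1$. Every element of the resulting basis satisfies
$\|\cdot\|\le NC^3$.

If a totally complex field is preferred, one can take $K(\sqrt{-1})$. Since $2$
is unramified in $K$, this field has ring of integers $\cO_K[\sqrt{-1}]$ and root
discriminant $2\rd(K)$. We make no claim that lattice problems in our fields are
hard. The fields have many subfields, and subfields can help an attacker
\cite{BBVLV17}.
\end{example}

\begin{example}[A Fourier transform over $\F_2$]
Take $p=2$ and $k=1$ in Main Theorem~\ref{main:2}. We obtain an isomorphism
$\cO_K/2\cO_K\cong\F_2^N$ that can be computed in both directions with
$O(N\log N)$ bit operations. Thus one element of $\cO_K$ carries $N$ bits, which
are added and multiplied in parallel. In a cyclotomic field of degree $N$, the
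number of primes above $2$ is only $O(N/\log N)$.
\end{example}

\begin{remark}
One problem remains open. The codes of \cite{Len86,Gur03} take as messages the
exponentially many elements of $\cO_K$ in a box of constant side. Main
Theorem~\ref{main:2} computes the residues of any given element quickly, but we
do not know an efficient way to index the elements of such a box. Nor do we know
an efficient algorithm that decodes the lattice $\ev_\infty(\cO_K)$ up to a
constant fraction of its minimum distance.
\end{remark}

\end{document}
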